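\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar{\varepsilon}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Weak KPZ universality on the line and for stationary states\\ via stochastic control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the weakly asymmetric growth model of Hairer and Quastel converges to the KPZ equation on the whole real line, in every $L^p$, for initial conditions of linear growth. For uniformly convex nonlinearities we also show that its stationary states, which are not explicit, converge to Brownian motion. The second result rests on a local Harnack inequality, uniform in the scaling parameter and in the initial and boundary data, which we obtain from a stochastic control problem.
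\end{abstract}

\section{Introduction}

The weakly asymmetric growth model
\begin{equation}\label{model}
\partial_t h=\partial_x^2h+\eps^{-1}F(\sqrt{\eps}\,\partial_xh)+\xi_\eps-C_\eps,\qquad (t,x)\in[0,\infty)\times\R,
\end{equation}
describes, on large scales, an interface whose speed depends weakly on its slope. Here $F$ is an even polynomial, $\xi_\eps$ is a space-time white noise $\xi$ mollified at scale $\eps$, and $C_\eps$ is a constant. The weak universality conjecture, which goes back to \cite{KPZ86}, predicts that as $\eps\to0$ the model is described by the KPZ equation
\begin{equation}\label{kpz}
\partial_th=\partial_x^2h+\lambda|\partial_xh|^2+\xi .
\end{equation}

Hairer and Quastel \cite{HQ18} proved this on the circle, using regularity structures. Their theorem has been extended to other noises, nonlinearities and smoothing mechanisms \cite{HS17,HX19,KWX24}, always on the circle and on bounded time intervals. They posed the extension to the real line as Problem 6 in their Section 1.3, and remarked that moment bounds uniform in $\eps$ seem very difficult to obtain.

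On the line, the case of quadratic $F$ is understood, because the Cole-Hopf transform makes it linear \cite{BG97,HL18,PR19}; see also \cite{ZZZ22}. Other nonlinearities have been treated for different models. The works \cite{GP16,DGP17} consider models with an explicit invariant measure, started from that measure, and \cite{AC24} considers discrete growth with weak noise. Closest to our setting, Yang \cite{Yan25} answered Problem 6 for a lattice discretization with product invariant measures, for initial laws whose density with respect to such a measure is polynomially bounded. Equation \eqref{model} has neither a Cole-Hopf transform nor an explicit invariant measure, and as far as we know the problem has remained open for it.

Less is known about long times. Stationary solutions of smoothly forced equations on the line were constructed in \cite{BL19,DGR21} for quadratic $F$, and in \cite{DDGLR23} for a class of non-quadratic ones. Their increments are expected to be Brownian on large scales, but little is known about them beyond regularity and integrability; see the discussion in \cite{GK26}. Convergence on bounded time intervals does not help here, since the limits $t\to\infty$ and $\eps\to0$ are taken in the wrong order.

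What is missing is an estimate which forgets the initial condition. For the KPZ equation on the torus, Perkowski and Villanueva Mariz \cite{PV25} found such an estimate. Following \cite{GP17}, they view the solution as the value of a control problem. They then condition the controlled diffusion to reach a region where the interface is high, and pay only the relative entropy of this conditioning. We adapt their idea to \eqref{model}, locally in space and uniformly in $\eps$.

The equation without noise shows why this is useful. If $F(p)=p^2$, then $e^h$ is a positive solution of the heat equation, and Harnack's inequality gives
\[ \min_{|x|\leq1}h(t+1,x)\geq\max_{|x|\leq 1}h(t,x)-C .\]
Hence an interface can have a large oscillation only while it grows fast, and a bound on its average speed is a bound on its average oscillation.

We write $\cH f$ for the Cole-Hopf solution of \eqref{kpz} started from $f$, and $B_\theta(x)=\theta x+B(x)/\sqrt2$, where $B$ is a two-sided Brownian motion independent of $\xi$. The constants $\lambda$ and $C_\eps$ are those of \cite{HQ18}, and are recalled below. We prove the following.

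\begin{theorem*}
Let $F$ be an even polynomial with $\lambda>0$, and let $T,R,p\geq 1$.
\begin{enumerate}[i.]
\item If $F''>0$, there are random variables $K_\eps$, with all moments bounded uniformly in small $\eps$, such that every solution of \eqref{model} on $[0,2]\times[-R-1,R+1]$ satisfies
\[\min_{|x|\leq R}h(2,x)\geq\max_{|x|\leq R}h(1,x)-K_\eps .\]
\item Let $f_\eps$ be Lipschitz functions with $|f_\eps(x)|\leq A(1+|x|)$ which converge locally uniformly to $f$. Then the solutions $h_\eps$ of \eqref{model} started from $f_\eps$ satisfy
\[\lim_{\eps\to0}\E\sup_{[0,T]\times[-R,R]}|h_\eps-\cH f|^p=0 .\]
\item Let $F''>0$ and $h_\eps(0,x)=\theta x$. Let $N_\eps\to\infty$ at an arbitrary rate, and let $\tau_\eps$ be uniform on $\{1,\dots,N_\eps\}$ and independent of $\xi$. Then
\[h_\eps(\tau_\eps+\cdot,\cdot)-h_\eps(\tau_\eps,0)\longrightarrow\cH B_\theta\quad\text{in law.}\]
The same limit holds for any family of stationary solutions of \eqref{model} with slope $\theta$.
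\end{enumerate}
\end{theorem*}

The three claims are Theorems \ref{harnack}, \ref{line} and \ref{stationary}. The case $\lambda<0$ follows by changing the sign of $h$. The second claim needs no convexity, and the Lipschitz constants of $f_\eps$ may diverge at any rate.

\paragraph{Structure of the paper}
Section 2 proves the first claim. We subtract from $h$ a reference solution $g$, which leads to a control problem for the diffusion with drift $\eps^{-1/2}F'(\sqrt\eps\,\partial_xg)$. This drift becomes singular as $\eps\to0$. In \cite{PV25} the cost of conditioning is estimated by a Zvonkin transform. Here we use instead that, by convexity, the difference of two reference solutions is a supermartingale along the diffusion. The reference solutions are taken from \cite{HQ18}, and live on boxes so small that they are close to solutions of the heat equation.

In Section 3 the same reference solutions serve as barriers. They control the solution at infinity, after which it can be trapped between two periodic solutions. Comparison with short-time solutions was recently used to prove global existence for singular SPDEs on the torus \cite{ES26,SS26}, and deducing convergence from monotonicity is in the spirit of \cite{BS91}.

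Section 4 derives a modulus of continuity from a path-crossing argument, of a kind familiar from one-dimensional parabolic equations \cite{Ang88} and last passage percolation \cite{CP15}. Section 5 bounds the speed of growth and proves the third claim. The growth of the mean height was also the source of tightness in \cite{DGR21}, for quadratic $F$ and fixed $\eps$.

\subsection{Preliminaries and notation}

Let $\rho$ be smooth, even in $x$, supported in $[-1,1]^2$ and of integral one. We set $\rho_\eps(t,x)=\eps^{-3}\rho(t/\eps^2,x/\eps)$ and $\xi_\eps=\rho_\eps*\xi$. Let $p_t$ be the kernel of $e^{t\partial_x^2}$ on $\R$, and let $\mathcal N$ be a centred Gaussian with variance $C_0=\|\partial_xp*\rho\|_{L^2(\R^2)}^2$. Then
\[\lambda=\tfrac12\E F''(\mathcal N),\qquad\hat\lambda=\E F(\mathcal N),\qquad C_\eps=\hat\lambda/\eps+c,\]
with $c$ as in Theorem \ref{hq}. Throughout, $\lambda>0$, $\deg F=2m$, $\kappa=1/(4m)$ and $F_\eps(p)=\eps^{-1}F(\sqrt\eps p)$. The parameter $\eps$ is always small, and \emph{bounded moments} means that each moment is bounded uniformly in $\eps$.

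A \emph{solution} on a rectangle $Q$ is continuous on $Q$ and solves \eqref{model} classically away from the parabolic boundary $\partial_pQ$, which consists of the bottom and the two lateral sides. A solution on the line has \emph{linear growth} if $|h(t,x)|/(1+|x|)$ is bounded on each strip $[0,T]\times\R$. Spaces of continuous functions carry the topology of locally uniform convergence.

We need the comparison principle in the following form.

\begin{lemma}\label{mp}
Let $w$ be the difference of two solutions on a compact rectangle $Q$, and let $w(z)>\mu$. Then a path in $\{w>\mu\}$ joins $z$ to $\partial_pQ$.
\end{lemma}

\begin{proof}
Let $U$ be the component of $z$ in the relatively open set $\{w>\mu\}$, and suppose that it misses $\partial_pQ$. Since $w=\mu$ on $\bar U\setminus U$, for small $\beta>0$ the maximum of $w-\beta t$ over $\bar U$ is attained in $U$. At that point the two solutions have the same gradient, so $\beta\leq\partial_tw=\partial_x^2w\leq0$, a contradiction.
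\end{proof}

\begin{lemma}\label{wp}
Almost surely, for every Lipschitz function $f$ there is a solution $g$ of linear growth with $g(0)=f$. If $h$ is a solution of linear growth with $h(0)\leq f$, then $h\leq g$, and likewise with the inequalities reversed. In particular $g$ is unique.
\end{lemma}

\begin{proof}
Fix $\eps$ and $T$. Mollify $f$ and cut off $\xi_\eps$ at distance $n$. The resulting problem has a solution with bounded gradient $u$, by the maximum principle for
\[\partial_tu=\partial_x^2u+F_\eps'(u)\partial_xu+\partial_x(\text{forcing}).\]
Let $W=(D^2+x^2)^{\kappa/2}$. For $u=\pm(1+t)W$, the first two terms on the right are $O(D^{-1/2}W)$. Since $\xi_\eps$ and $\partial_x\xi_\eps$ grow at most logarithmically, the third is bounded by $W/2$ for large $D$. So these two functions are barriers, and $|u|\leq C(1+|x|)^\kappa$ uniformly in $n$. By parabolic regularity we can let $n\to\infty$, and we obtain a solution $g$ with the same gradient bound. Duhamel's formula gives $|g-f|\leq C(1+|x|)^{1/2}$.

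Suppose now that $h-g-\beta e^{\Lambda t}(1+x^2)$ has a positive maximum on $[0,T]\times\R$. By linear growth, at that point $|\partial_xh-\partial_xg|=2\beta e^{\Lambda t}|x|$ is bounded independently of $\beta$ and $\Lambda$. Subtracting the equations gives $\Lambda(1+x^2)\leq2+C(1+|x|)|x|$, which is false for large $\Lambda$. Let $\beta\to0$. The reverse inequality is proved in the same way.
\end{proof}

Next we recall some facts about the limit. For $L\geq1$ let $\xi^L$ be the periodic extension of $\xi|_{\R\times[-L/2,L/2)}$, and let $\xi^\infty=\xi$. Let $Z^L[z]$ be the It\^o solution of $\partial_tZ=\partial_x^2Z+\lambda Z\xi^L$ on the line, for a continuous initial condition $z$ of at most exponential growth. It is linear and monotone in $z$. The standard moment and continuity estimates \cite{Wal86,BG97} give, for all $k,r,T$ and with $C$ independent of $L$ and $x$,
\begin{equation}\label{she1}
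\E\sup_{t\leq T,\,|y-x|\leq r}|Z^L[z](t,y)|\leq C\sup_ye^{-k|x-y|}|z(y)|,
\end{equation}
as well as
\begin{equation}\label{she2}
Z^L[z]\to Z^\infty[z]\quad\text{locally uniformly in probability as }L\to\infty.
\end{equation}
By \cite[Sections 2 and 3]{AJRS22}, $Z^\infty[z](t,x)=\int G(t,x;y)z(y)\dd y$ for a continuous kernel $G$, and there is an almost surely finite $\mathcal C=\mathcal C(T)$ with
\begin{equation}\label{green}
\frac{1}{\mathcal C(1+x^4+y^4)}\leq\frac{G(t,x;y)}{p_t(x-y)}\leq\mathcal C(1+x^4+y^4),\qquad 0<t\leq T.
\end{equation}
We set $\cH f=\lambda^{-1}\log Z^\infty[e^{\lambda f}]$. By \eqref{green}, $\cH$ is almost surely continuous on each set $\{f\in C(\R):|f(x)|\leq A(1+|x|)\}$.

\begin{theorem}[\cite{BG97,BQS11,JRS22}]\label{kpzfacts}
Let $\theta\in\R$.
\begin{enumerate}[i.]
\item The process $\cH B_\theta(t,\cdot)-\cH B_\theta(t,0)$ has the law of $B_\theta$. Moreover $\E\,\cH B_\theta(t,0)=t\,v(\theta)$ with $v(\theta)=v(0)+\lambda\theta^2$, and $t^{-1}\cH B_\theta(t,0)\to v(\theta)$ in every $L^p$ as $t\to\infty$.
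\item If $f$ is continuous and $f(x)/x\to\theta$ as $|x|\to\infty$, then $\cH f(t,\cdot)-\cH f(t,0)\to B_\theta$ in law as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{HQ18}, Theorem 1.2]\label{hq}
There is a constant $c$ with the following property. If $f$ is Lipschitz and $L$-periodic, then the solution of \eqref{model} with forcing $\rho_\eps*\xi^L$, started from $f$, converges in probability to $\lambda^{-1}\log Z^L[e^{\lambda f}]$, uniformly on $[0,T]\times\R$.
\end{theorem}

The cited theorem covers smooth $f$ and $L=2\pi$. Lipschitz data follow by comparison. Other periods follow by scaling, a priori with a constant $c_L$, but this constant does not depend on $L$. Indeed, let $l=\min(L,L')/4$. Start the $L$-periodic solution from $0$, and the $L'$-periodic one from some $f\geq0$ which vanishes near the origin and equals $1$ at $\pm l$. For small $t$, comparison on $[0,t]\times[-l,l]$ followed by $\eps\to0$ gives, with probability close to one,
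\[\lambda(c_L-c_{L'})t\leq\log Z^{L'}[e^{\lambda f}](t,0)-\log Z^L[1](t,0).\]
The noises and the data agree near the origin, so the chaos expansion shows that the right side is $o(t)$ in probability. Thus $c_L\leq c_{L'}$, and we conclude by symmetry.

\section{Lower bound}

\subsection{Warm-up: The case of a given drift}

Let $Q_0=[0,1]\times[-2,2]$ and $\lambda_0>0$, let $b$ be smooth on $Q_0$, and let $w\in C^{1,2}(Q_0)$ satisfy
\begin{equation}\label{super}
\partial_tw\geq\partial_x^2w+b\,\partial_xw+\lambda_0|\partial_xw|^2 .
\end{equation}
Let $P_x$ be the law of the diffusion
\[\dd\gamma_r=b(1-r,\gamma_r)\dd r+\sqrt2\,\dd W_r,\qquad\gamma_0=x,\]
where $W$ is a Brownian motion. We stop it at the time $\tau_0\leq1$ when $(1-r,\gamma_r)$ reaches $\partial_pQ_0$. The next lemma is the half of the variational representation \cite{BD98,GP17,PV25} that we need; $H$ denotes relative entropy.

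\begin{lemma}\label{control}
For every stopping time $\tau\leq\tau_0$,
\[w(1,x)\geq\sup_{P'\ll P_x}\Big\{E_{P'}[w(1-\tau,\gamma_\tau)]-\lambda_0^{-1}H(P'|P_x)\Big\}.\]
In particular, if $w(1-\tau,\gamma_\tau)\geq\mu$ on an event $E$, then $w(1,x)\geq\mu+\lambda_0^{-1}\log P_x(E)$.
\end{lemma}

\begin{proof}
By \eqref{super} and It\^o's formula, $\exp(\lambda_0w(1-r,\gamma_r))$ is a supermartingale up to $\tau_0$. The first claim follows from Jensen's inequality. For the second take $P'=P_x(\cdot\,|E)$, which has entropy $-\log P_x(E)$.
\end{proof}

In \cite{PV25} the diffusion is steered into an interval on which the interface is high. We only know the height at one point, which the diffusion cannot be forced to hit at finite cost. As in the classical probabilistic proof of Harnack's inequality in the plane, we steer it around that point instead. Let
\[J_+=[1,3/2],\qquad J_-=-J_+,\qquad E_\pm=\{\tau_0=1,\ \gamma_1\in J_\pm\}.\]

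\begin{proposition}\label{boxharnack}
Suppose that $w$ satisfies \eqref{super} and the conclusion of Lemma \ref{mp} on $Q_0$, and that $P_x(E_\pm)\geq q>0$ for both signs and all $|x|\leq3/2$. Then, with $C_q=\lambda_0^{-1}\log(1/q)$,
\begin{align}
\min_{|x|\leq1}w(1,x)&\geq\max_\pm\min_{J_\pm}w(0,\cdot)-C_q,\label{spread}\\
\max_\pm\min_{J_\pm}w(1,\cdot)&\geq\max_{|x|\leq1}w(1,x)-C_q.\label{point}
\end{align}
\end{proposition}

\begin{proof}
The first inequality is Lemma \ref{control} with $\tau=\tau_0$ and $E=E_\pm$.

For the second, let $\mu=w(1,x_0)$ with $|x_0|\leq1$. Call a continuous path $\gamma:[0,1]\to(-2,2)$ \emph{low} if $w(1-r,\gamma_r)<\mu$ for all $r$. Suppose there is a low path $\gamma^+$ from $J_+$ to $J_-$ and a low path $\gamma^-$ from $J_-$ to $J_+$. Then $\gamma_0^-<x_0<\gamma_0^+$, and the two paths meet before time $1$. Their graphs therefore separate $(1,x_0)$ from $\partial_pQ_0$. The maximum of $w$ on these graphs is smaller than $\mu$, which contradicts the conclusion of Lemma \ref{mp}.

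So for one of the signs there is no low path from $J_\pm$ to $J_\mp$. For $x\in J_\pm$, the diffusion then hits $\{w\geq\mu\}$ on the event $E_\mp$. Apply Lemma \ref{control} with $\tau$ the minimum of this hitting time and $\tau_0$.
\end{proof}

\subsection{The case of the growth model}

\subsubsection{Reference solutions}

Let $\psi_0(x)=\cos(\pi x/4)$. Let $\psi_\pm:[-2,2]\to[0,1]$ be smooth, nonzero and supported in $J_\pm$, and extend them to $8$-periodic functions which are odd about $x=2$. We write $u^\psi(t)=e^{t\partial_x^2}\psi$. The functions $u^{\psi_0}$ and $u^{\psi_\pm}$ vanish at $x=\pm2$, and are positive in between for $t>0$. Set
\[\Psi=\{0,\psi_0,-\psi_0,-\psi_+,-\psi_-\},\qquad 2q=\min_\pm\min_{|x|\leq3/2}u^{\psi_\pm}(1,x),\qquad\delta_0=q/5\leq1/10 .\]

For $n\geq1$ we define a length $\ell_n$ and an amplitude $\alpha_n$ by
\[
\begin{array}{lll}
\ell_n=2^{-n},&\alpha_n=\ell_n^{1/2-\kappa}&\text{if }2^{-n}\geq\sqrt\eps\quad\text{(coarse generations)},\\[2pt]
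\ell_n=2^{-4n},&\alpha_n=\ell_n^{1-\kappa}&\text{otherwise}\quad\text{(fine generations)}.
\end{array}\]
In both cases $2^{-4n}\leq\ell_n\leq2^{-n}$ and $\ell_n^{1-\kappa}\leq\alpha_n\leq1$. Fine generations have $\ell_n\leq\eps^2$.

A \emph{box of generation $n$} is a set $Q=[s,s+\ell_n^2]\times[y-2\ell_n,y+2\ell_n]$ with $s\in\ell_n^2\Z$ and $y\in\ell_n\Z$. The map $(t,x)\mapsto(s+\ell_n^2t,y+\ell_nx)$ identifies $Q_0$ with $Q$, and we call $(t,x)$ the box coordinates.

For $\psi\in\Psi$, let $g^\psi$ solve \eqref{model} on the circle $[y-4\ell_n,y+4\ell_n)$, starting at time $s$ from $\alpha_n\psi((\cdot-y)/\ell_n)$. In a coarse generation the forcing is the mollification of the periodized white noise. In a fine generation it is $\xi_\eps$ times a smooth cutoff which equals one on $Q$. In both cases $g^\psi$ is a smooth solution of the original equation on $Q$.

\begin{definition}
The box $Q$ is \emph{good} if, in box coordinates, $|\alpha_n^{-1}g^\psi-u^\psi|\leq\delta_0$ on $Q_0$ for all $\psi\in\Psi$.
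\end{definition}

To show that boxes are good we use the three ingredients of the proof of Theorem \ref{hq}. This is the only place where regularity structures enter directly. We write $\mathrm{He}_k(\cdot,V)$ for the Hermite polynomials with variance $V$.

\begin{proposition}[\cite{HQ18}, Theorem 4.16 and its proof, Proposition 5.9, Theorem 6.1, Section 7]\label{inputs}
On $[0,1]\times\R/8\Z$, consider the regularity structure of \cite{HQ18}, with its norms $\tn{\cdot}_\eps$ on admissible models, its spaces $\mathcal D_\eps=\mathcal D_\eps^{\gamma,\eta}$ of modelled distributions, and the renormalized models $\mathfrak M_\eps$ built from $\xi_\eps$. Consider the fixed point problem
\begin{equation}\label{fp}
U=e^{t\partial_x^2}\psi+\mathcal P\mathbf 1_+\Xi+\sum_{j=1}^ma_j\mathcal N_j(U),\qquad
\mathcal N_j(U)=\mathcal P\mathbf 1_+\mathcal Q_{\leq0}\hat{\mathcal E}^{j-1}\mathcal Q_{\leq0}(\mathcal DU)^{2j},
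\end{equation}
with $\psi$ smooth.
\begin{enumerate}[i.]
\item The norms $\tn{\mathfrak M_\eps}_\eps$ have bounded moments.
\item Uniformly in $\eps$ and over models of bounded norm, the first two terms in \eqref{fp} are bounded in $\mathcal D_\eps$, the maps $\mathcal N_j$ are bounded and Lipschitz on balls of $\mathcal D_\eps$, and the reconstruction $\mathcal R$ is bounded from $\mathcal D_\eps$ to $L^\infty$.
\item If $U$ solves \eqref{fp} for $\mathfrak M_\eps$, then $h=\mathcal RU$ starts from $\psi$ and solves
\begin{equation}\label{ren}
\partial_th=\partial_x^2h+\eps^{-1}\sum_{j=1}^ma_j\mathrm{He}_{2j}(\sqrt\eps\,\partial_xh,V_\eps)+\xi_\eps-c_\eps(a).
\end{equation}
Here $V_\eps=C_0+O(\eps)$, and $c_\eps(a)$ is bounded uniformly in $\eps$ and in bounded $a$.
\end{enumerate}
\end{proposition}

Concerning i., it is enough to know that the models converge in probability. Their norms are suprema of random variables in a fixed finite sum of Wiener chaoses, and for these tightness implies bounded moments \cite{Bor84}.

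\begin{lemma}\label{goodprob}
For every $p$, a box of generation $n$ is good with probability at least $1-C_p2^{-pn}$, uniformly in $\eps$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Write $\ell=\ell_n$ and use box coordinates.

\emph{Coarse generations.} Let $\beps=\eps/\ell\leq\sqrt\eps$ and $\sigma=\ell^\kappa$. The function $\tilde g=\ell^{-1/2}g^\psi$ starts from $\sigma^{-1}\psi$ and solves
\[\partial_t\tilde g=\partial_x^2\tilde g+\ell^{1/2}\big(F_{\beps}(\partial_x\tilde g)-\hat\lambda/\beps\big)+\tilde\xi_{\beps}-\ell^{3/2}c,\]
where $\tilde\xi$ is a white noise on $\R\times\R/8\Z$. Expand $F=\sum_{j=0}^m\mu_j\mathrm{He}_{2j}(\cdot,V_{\beps})$. The $\mu_j$ are bounded and $\mu_0=\hat\lambda+O(\beps)$. Hence $\tilde g$ differs by a deterministic $O(1)$ term from the solution of \eqref{ren} with parameter $\beps$, coefficients $a_j=\ell^{1/2}\mu_j$ and initial condition $\sigma^{-1}\psi$.

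We now scale the noise by $\sigma$. Let $\Sigma$ multiply each symbol by $\sigma^k$, where $k$ is the number of occurrences of $\Xi$ in it. If $\mathfrak M_{\beps}=(\Pi,\Gamma)$, then $\mathfrak M^\sigma=(\Pi\Sigma,\Sigma^{-1}\Gamma\Sigma)$ is again an admissible model. Each component of the model is either deterministic or is multiplied by a positive integer power of $\sigma$. Therefore
\[\tn{\mathfrak M^\sigma}_{\beps}\leq C\big(1+\sigma\tn{\mathfrak M_{\beps}}_{\beps}\big).\]
The map $\Sigma$ respects products and intertwines the operations in \eqref{fp}. So $U$ solves \eqref{fp} for $\mathfrak M^\sigma$, with coefficients $a_j\sigma^{1-2j}$ and datum $\psi$, exactly when $\sigma^{-1}\Sigma U$ solves it for $\mathfrak M_{\beps}$, with coefficients $a_j$ and datum $\sigma^{-1}\psi$. By the choice of $\kappa$,
\[|a_j\sigma^{1-2j}|\leq C\ell^{1/2-(2m-1)\kappa}=C\sigma .\]
On the event $\sigma\tn{\mathfrak M_{\beps}}_{\beps}\leq1$, Proposition \ref{inputs}.ii shows that the problem for $\mathfrak M^\sigma$ is a contraction on the unit ball around its first two terms, and that the nonlinear terms are $O(\sigma)$. Let $Y$ solve $\partial_tY=\partial_x^2Y+\tilde\xi_{\beps}$ with $Y(0)=0$. Since $\alpha_n^{-1}g^\psi=\sigma\tilde g$, we obtain
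\[\|\alpha_n^{-1}g^\psi-u^\psi\|_\infty\leq C\sigma(1+\|Y\|_\infty).\]
Both $\|Y\|_\infty$ and $\tn{\mathfrak M_{\beps}}_{\beps}$ have bounded moments, and Markov's inequality gives the claim.

\emph{Fine generations.} Now $\hat g=\alpha_n^{-1}g^\psi$ solves
\[\partial_t\hat g=\partial_x^2\hat g+\ell^{1+\kappa}\big(F_\eps(\ell^{-\kappa}\partial_x\hat g)+\chi\xi_\eps-C_\eps\big),\]
where $\chi$ is the cutoff. By comparison with $u^\psi\pm\beta t$ we get $|\hat g-u^\psi|\leq\beta$, where
\[\beta=C\ell\big(\eps^{-1}+\ell^{-1/2}+\|\chi\xi_\eps\|_\infty\big).\]
Since $\ell\leq\eps^2$ and $\eps^{3/2}\|\chi\xi_\eps\|_\infty$ has bounded moments, $\|\beta\|_{L^p}\leq C_p\ell^{1/4}$. We conclude again by Markov's inequality.
\end{proof}

Let $R_n=256^n$. We denote by $\nu_\eps\geq1$ the smallest integer such that, for all $n\geq\nu_\eps$, every box of generation $n$ in $[0,R_n]\times[-R_{n+1},R_{n+1}]$ is good. There are at most $C2^{28n}$ such boxes, so Lemma \ref{goodprob} shows that
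\begin{equation}\label{nu}
2^{\nu_\eps}\text{ has bounded moments.}
\end{equation}

\subsubsection{Proof of the lower bound}

Assume that $F''>0$, and let $\lambda_0=\frac12\inf F''$, which is positive because $F$ is a polynomial. Then $F_\eps''\geq2\lambda_0$ for every $\eps$. Fix a box of side $\ell$ and let $b=\ell F_\eps'(\partial_xg^0)$, where the derivative is taken in the original variables. For any solution $h$, the difference $w=h-g^0$ satisfies \eqref{super} in box coordinates.

We have no bound on $b$ that is uniform in $\eps$. The reference solutions nevertheless tell us where the diffusion goes.

\begin{lemma}\label{steer}
If the box is good, then $P_x(E_\pm)\geq q$ for all $|x|\leq3/2$.
\end{lemma}

\begin{proof}
Let $\phi=\alpha_n^{-1}(g^0-g^{-\psi_\pm})$, so that $|\phi-u^{\psi_\pm}|\leq2\delta_0$. By \eqref{super} for $h=g^{-\psi_\pm}$, the process $\phi(1-r,\gamma_r)$ is a submartingale. The function $u^{\psi_\pm}$ vanishes on the lateral sides of $Q_0$ and is at most $1_{J_\pm}$ on the bottom. Optional stopping at $\tau_0$ gives
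\[2q-2\delta_0\leq\phi(1,x)\leq P_x(E_\pm)+2\delta_0.\qedhere\]
\end{proof}

\begin{theorem}\label{harnack}
Let $F''>0$ and $R\geq1$. There are functions $K_\eps\geq0$ of the noise, with bounded moments, such that every solution on $[0,2]\times[-R-1,R+1]$ satisfies
\[\min_{|x|\leq R}h(2,x)\geq\max_{|x|\leq R}h(1,x)-K_\eps.\]
\end{theorem}

\begin{proof}
Let $n$ be the smallest integer with $n\geq\nu_\eps$ and $2^n\geq4R$, and write $\ell=\ell_n$. Given $|x|,|x'|\leq R$, set
\[t_k=1+k\ell^2,\qquad x_k=x+k\ell^2(x'-x),\qquad0\leq k\leq\ell^{-2}.\]
Since $|x_{k+1}-x_k|\leq\ell/2$, there is $y\in\ell\Z$ within distance $\ell$ of both $x_k$ and $x_{k+1}$. Consider the two boxes centred at $y$ which end and begin at time $t_k$. Both are good, so Proposition \ref{boxharnack} applies in each of them by Lemmas \ref{mp} and \ref{steer}. We use \eqref{point} in the earlier box and \eqref{spread} in the later one. As $|g^0|\leq\delta_0$ in both, this gives
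\[h(t_{k+1},x_{k+1})\geq h(t_k,x_k)-2C_q-4\delta_0.\]
Summing over $k$ yields the claim with $K_\eps=(2C_q+1)2^{8n}$, which has bounded moments by \eqref{nu}.
\end{proof}

\section{Convergence on the real line}

No convexity is assumed in this section or the next.

\subsection{Growth at infinity}

Reference solutions of generation $n$ have slopes of order $\alpha_n/\ell_n\to\infty$. We use them to show that a large value of $h$ must come from a much larger value further out, which linear growth forbids.

\begin{proposition}\label{growth}
For all $A,T\geq1$ there are functions $K_\eps$ of the noise, with bounded moments, such that every solution of linear growth with $|h(0,x)|\leq A(1+|x|)$ satisfies
\[|h(t,x)|\leq K_\eps(1+|x|),\qquad(t,x)\in[0,T]\times\R.\]
\end{proposition}

\begin{proof}
We prove the upper bound. The lower bound is the same with $g^{\psi_0}$ in place of $g^{-\psi_0}$. We may take $T$ to be an integer. Let $n\geq\nu_\eps$ with $R_n\geq T$, and set
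\[m_n=\max_{[0,T]\times[-R_n,R_n]}h,\qquad\sigma_n=\frac{\alpha_n}{30\ell_n}\geq\frac{2^{\kappa n}}{30},\qquad\omega(x)=\sigma_n(|x|-R_n)_+.\]
For $0\leq k<T\ell_n^{-2}$, let $M_k$ be the maximum of $h-\omega$ on $[k\ell_n^2,(k+1)\ell_n^2]\times[-R_{n+1},R_{n+1}]$. Let $M_{-1}$ be the corresponding maximum at time zero. We claim that
\begin{equation}\label{onestep}
M_k\leq\max\{M_{k-1}+\alpha_n,\ m_{n+1}-\sigma_nR_n\}.
\end{equation}

Let $M_k$ be attained at $(t_*,x_*)$. If $|x_*|\geq R_{n+1}-3$, then $\omega(x_*)\geq\sigma_nR_n$ and we are done. Otherwise take the box in this time slab whose centre is nearest to $x_*$. It is good, and $\omega\leq\omega(x_*)+\alpha_n/10$ on it. Let $w=h-g^{-\psi_0}-\omega(x_*)$. Since $u^{\psi_0}\geq0.4$ on $[0,1]\times[-1/2,1/2]$ and $\delta_0\leq0.1$, we have
\[
\begin{array}{ll}
w\geq M_k+0.3\,\alpha_n&\text{at }(t_*,x_*),\\
w\leq M_k+0.2\,\alpha_n&\text{on the lateral sides},\\
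w\leq M_{k-1}+1.2\,\alpha_n&\text{on the bottom}.
\end{array}\]
By Lemma \ref{mp} the maximum of $w$ is attained on the bottom, and \eqref{onestep} follows.

We iterate \eqref{onestep}, using $\alpha_n\leq1$ and $\ell_n^{-2}\leq R_n$. For $s_n=m_n/R_n$ we find
\[s_n\leq\max\{257A,\ 256s_{n+1}-\sigma_n\}+T.\]
Let $D=257A+T$. By linear growth $(s_n)$ is bounded, while $\sigma_n\to\infty$. Hence $s_n\leq D$ for all sufficiently large $n$. Let $n_1\geq\nu_\eps$ be minimal with $R_{n_1}\geq T$ and $2^{\kappa n_1}\geq30\cdot256D$. For $n\geq n_1$, the bound $s_{n+1}\leq D$ implies $s_n\leq D$. By downward induction, $s_n\leq D$ for all $n\geq n_1$. Thus $h(t,x)\leq D\max\{R_{n_1},256|x|\}$, and we conclude by \eqref{nu}.
\end{proof}

\subsection{Proof of the convergence}

For later use we allow random initial conditions, which may depend on the noise.

\begin{theorem}\label{line}
Along a sequence $\eps\to0$, let $h_\eps$ be random solutions of linear growth and let $f_\eps=h_\eps(0,\cdot)$. Suppose that $(f_\eps)$ is tight in $C(\R)$ and that $A_\eps=\sup_x|f_\eps(x)|/(1+|x|)$ is tight. Then for all $T$ and $r$,
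\[\sup_{[0,T]\times[-r,r]}|h_\eps-\cH f_\eps|\to0\quad\text{in probability.}\]
If $A_\eps$ is bounded by a deterministic constant, the convergence holds in every $L^p$.
\end{theorem}

\begin{proof}
\emph{Step 1: a fixed Lipschitz initial condition $f$.} Let $\eta>0$ and $z=e^{\lambda f}$. By Proposition \ref{growth} there is a constant $K$ such that, for each $\eps$, with probability at least $1-\eta$,
\begin{equation}\label{K}
|h_\eps(t,x)|\leq K(1+|x|)\quad\text{on }[0,T]\times\R .
\end{equation}
Let $k=\lambda K+1$. Let $\chi:\R\to[0,1]$ be smooth, equal to one on $[-1/4,1/4]$ and supported in $[-1/2,1/2]$, and write $\chi_R=\chi(\cdot/R)$. For large $R$ we define on $[-2R,2R]$
\[z^-=\chi_Rz+e^{-kR},\qquad z^+=\chi_Rz+(1-\chi_R)e^{kR},\]
and extend these functions with period $L=4R$. Let $g_\eps^\pm$ be the periodic solutions started from $\lambda^{-1}\log z^\pm$. They solve the original equation on $[0,T]\times[-R,R]$, and $e^{\lambda g^\pm_\eps}\to Z^L[z^\pm]$ by Theorem \ref{hq}.

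We compare them with $h_\eps$ on the parabolic boundary. On $[-R,R]$ we have $z\leq z^+$ and $z^-\leq(1+e^{\lambda K-R})z$. Next let $x=\pm R$. Since $z^-(y)\leq2e^{-kR}e^{4k|y-x|}$, the bound \eqref{she1} gives
\[\E\sup_{t\leq T}Z^L[z^-](t,x)\leq Ce^{-kR}.\]
Since $z^+\geq e^{kR}\chi(\cdot-x)$, the variable $e^{-kR}\min_{t\leq T}Z^L[z^+](t,x)$ stochastically dominates $\min_{t\leq T}Z^L[\chi](t,0)$. By \eqref{she2} and \eqref{green}, the latter converges to a positive random variable as $R\to\infty$.

Recall that $k>\lambda K$. For $R$ large and then $\eps$ small, with probability at least $1-\eta$ we therefore have $g^-_\eps\leq-K(1+R)$ and $g_\eps^+\geq K(1+R)$ on both lateral sides. Together with \eqref{K} and Lemma \ref{mp}, this gives
\[g_\eps^--\eta\leq h_\eps\leq g_\eps^+\quad\text{on }[0,T]\times[-R,R],\]
with probability at least $1-2\eta$. Finally, $\sup_ye^{-5k|y|}|z^\pm(y)-z(y)|\to0$ as $R\to\infty$. By \eqref{she1} and \eqref{she2}, both $Z^L[z^\pm]$ converge to $Z^\infty[z]$ locally uniformly in probability. As $\eta$ is arbitrary, $h_\eps\to\cH f$.

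\emph{Step 2: general initial conditions.} Choose $A$ and a compact set $\mathcal K$ of functions bounded by $A(1+|x|)$ such that $\P(f_\eps\in\mathcal K)\geq1-\eta$. By \eqref{green} there are $R$ and an event of probability at least $1-\eta$ with the following property. Whenever $f,f'$ are bounded by $(A+1)(1+|x|)$ and $|f-f'|\leq\eta$ on $[-R,R]$, we have $|\cH f-\cH f'|\leq2\eta$ on $[0,T]\times[-r,r]$.

By compactness there are finitely many such pairs $\underline f_i\leq\bar f_i$, consisting of Lipschitz functions, so that each element of $\mathcal K$ lies between the members of one pair. By Lemma \ref{wp}, $h_\eps$ then lies between the corresponding two solutions. We apply Step 1 to these finitely many solutions and let $\eta\to0$.

If $A_\eps\leq A$, then $h_\eps$ has locally bounded moments by Proposition \ref{growth}. So does $\cH f_\eps$, since it lies between $\cH(\pm A(1+|\cdot|))$, to which Step 1 and Fatou's lemma apply. This gives the convergence in $L^p$.
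\end{proof}

The second claim of the introduction follows from this and the continuity of $\cH$.

\section{Modulus of continuity}

To apply Theorem \ref{line} after a very long time, we need compactness of the profile at that time. We show that a bound in the supremum norm suffices.

\begin{proposition}\label{modulus}
For all $M\geq1$ and $\eta\in(0,1)$ there is $r>0$ with the following property. For each sufficiently small $\eps$, on an event of probability at least $1-\eta$, every solution on $[0,1]\times[-3,3]$ with $|h|\leq M$ satisfies
\[|h(1,x')-h(1,x)|\leq\eta\qquad\text{for }x,x'\in[-1,1],\ |x-x'|\leq r.\]
\end{proposition}

\begin{proof}
By reflection symmetry it is enough to bound $h(1,x')-h(1,x)$ from above for $x<x'$. After a time shift we may work on $Q=[0,t]\times[-3,3]$ and prove the bound at time $t$, for a deterministic $t\leq1$ of our choice.

Let $Z(s,x)=\int_2^\infty G(s,x;y)\dd y$. By \eqref{green}, with probability tending to one as $t\to0$,
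\[\sup_{s\leq t}Z(s,-3)\leq e^{-6/t},\qquad\inf_{s\leq t}Z(s,3)\geq e^{-1/(20t)},\qquad e^{-3/t}\leq Z(t,x)\leq e^{-1/(5t)}\ \text{ for }|x|\leq1.\]
Fix $t<1/(30\lambda M)$ for which this probability is close to one.

Let $\chi^-\leq1_{[2,\infty)}\leq\chi^+$ be smooth functions with values in $[0,1]$ which agree with the indicator outside $[2-\beta,2+\beta]$. Let $g^-\leq g^+$ be the solutions started from $\lambda^{-1}\log(\beta+\chi^\pm)$. Write $\Gamma_-=\partial_pQ\cap\{x\leq2\}$ and $\Gamma_+=\partial_pQ\cap\{x\geq2\}$. By Theorem \ref{line} and \eqref{green}, for $\beta$ small and then $\eps$ small, with probability close to one,
\begin{gather*}
\lambda g^-\leq-\frac5t\ \text{ on }\Gamma_-,\qquad\lambda g^+\geq-\frac1{10t}\ \text{ on }\Gamma_+,\\
-\frac4t\leq\lambda g^\pm\leq-\frac1{6t}\quad\text{and}\quad|g^\pm-\lambda^{-1}\log Z|\leq\frac\eta3\quad\text{on }\{t\}\times[-1,1].
\end{gather*}
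On this event we claim that, for $-1\leq x<x'\leq1$,
\begin{equation}\label{cross}
h(t,x')-h(t,x)\leq g^+(t,x')-g^-(t,x).
\end{equation}
Otherwise there is $\mu$ with $(h-g^-)(t,x)<\mu<(h-g^+)(t,x')$. Then
\[-M+\frac{1}{6\lambda t}<\mu<M+\frac4{\lambda t}.\]
By the choice of $t$, it follows that $h-g^->\mu$ on $\Gamma_-$ and $h-g^+<\mu$ on $\Gamma_+$. By Lemma \ref{mp}, a path in $\{h-g^-<\mu\}$ joins $(t,x)$ to $\Gamma_+\setminus\Gamma_-$, and a path in $\{h-g^+>\mu\}$ joins $(t,x')$ to $\Gamma_-\setminus\Gamma_+$. The four endpoints interlace on the boundary of $Q$, so the paths intersect. This is impossible, because $g^-\leq g^+$.

The right side of \eqref{cross} is at most $2\eta/3+\lambda^{-1}\log(Z(t,x')/Z(t,x))$. We conclude by the uniform continuity of $\log Z(t,\cdot)$ on $[-1,1]$.
\end{proof}

\section{Stationary states}

\subsection{The speed of growth}

We need an upper bound on the speed which is uniform in time. It must also be sharp, since otherwise the limit could be a mixture of Brownian motions with different drifts. We reduce it to a last passage estimate, proved by the decomposition into levels used for lattice animals \cite{Mar02}.

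\begin{lemma}\label{lpp}
Let $(X_{r,i})_{0\leq r<k,\,i\in\Z}$ be nonnegative random variables, each with the law of $X$. Suppose that the even rows are independent, and that the odd rows are independent. Then for $\delta>0$,
\[\E\sup_{i_0=0,\,i_1,\dots,i_k}\sum_{r=0}^{k-1}\big(X_{r,i_r}-\delta|i_{r+1}-i_r|\big)\leq Ck\big(\|X\|_{L^3}+\delta^{-1}\|X\|_{L^3}^2\big).\]
\end{lemma}

\begin{proof}
Let $\pi(s)=\P(X>s)$. For a level $s$, a penalty $\beta>0$ and a fixed parity, set
\[\Lambda=\sup_{i_0=0,\,i_1,\dots,i_k}\Big(\#\{r\text{ of that parity}:X_{r,i_r}>s\}-\beta\sum_r|i_{r+1}-i_r|\Big).\]
We record the sites $(r_l,y_l)$ that are counted, and put $y_0=0$. By the triangle inequality,
\[e^\Lambda\leq\sum_{j\geq0}\ \sum_{r_1<\dots<r_j}\ \sum_{y_1,\dots,y_j}\ \prod_{l=1}^je^{1-\beta|y_l-y_{l-1}|}1_{\{X_{r_l,y_l}>s\}},\]
where all $r_l$ have the given parity. By independence, $\E e^\Lambda\leq(1+e\pi(s)(1+2/\beta))^k$. Jensen's inequality gives $\E\Lambda\leq ek\pi(s)(1+2/\beta)$.

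Now let $I=\int_0^\infty\sqrt{\pi(s)}\,\dd s\leq3\|X\|_{L^3}$ and choose $\beta=\delta\sqrt{\pi(s)}/(2I)$. Integrating over $s$ and adding the two parities, the penalties add up to $\delta$. We obtain the bound $2ek(\E X+4I^2/\delta)$.
\end{proof}

\begin{proposition}\label{speed}
Let $\theta\in\R$ and $\delta\in(0,1]$, and let $\hat h_\eps$ be the solution started from $\theta x+\delta|x|$. There is an integer $S$ such that, for all sufficiently small $\eps$ and all $k\geq1$,
\[\E\big(\hat h_\eps(kS,0)-kS\,v(\theta)\big)_+\leq C_\theta\,\delta\,kS .\]
\end{proposition}

\begin{proof}
Let $g_{n,j}$ be the solution started at time $nS$ from $\theta x+2\delta|x-jS|$, and set
\[X_{n,j}=\Big(S^{-1}\max_{|x-jS|\leq S}\big(g_{n,j}((n+1)S,x)-\theta x\big)-v(\theta)\Big)_+ .\]
These variables have a common law. Row $n$ depends only on $\xi$ at times in $[nS-\eps^2,(n+1)S+\eps^2]$, so rows of equal parity are independent.

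We first show that $\|X_{0,0}\|_{L^3}\leq C_\theta\delta$ for $S$ large and then $\eps$ small. By Theorem \ref{line} we may replace $g_{0,0}$ by $\cH f$, where $f(x)=\theta x+2\delta|x|$. The variable $D=\sup_x(-B_0(x)-\delta|x|)$ has all moments, and $f\leq D+\max_\pm B_{\theta\pm3\delta}$. Since the stochastic heat equation is linear,
\[\cH f\leq D+\lambda^{-1}\log2+\max_\pm\cH B_{\theta\pm3\delta}.\]
By Theorem \ref{kpzfacts}.i, the $L^3$ norm in question is at most $\max_\pm|v(\theta\pm3\delta)-v(\theta)|+3\delta+o(1)$ as $S\to\infty$. This gives the desired bound.

Next, let
\[M_{n,j}=S^{-1}\max_{|x-jS|\leq S}\big(\hat h_\eps(nS,x)-\theta x\big)-nv(\theta),\qquad M^*_{n,j}=\sup_i\big(M_{n,i}-2\delta|i-j|\big).\]
For every $x\in\R$,
\[\hat h_\eps(nS,x)\leq S\big(nv(\theta)+M_{n,j}^*+2\delta\big)+g_{n,j}(nS,x).\]
Lemma \ref{wp} therefore gives $M_{n+1,j}\leq M^*_{n,j}+2\delta+X_{n,j}$. We iterate this, starting from $M_{0,i}\leq\delta(|i|+1)$. Half of the penalty absorbs the term $\delta|i|$, and so
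\[M_{k,0}\leq3\delta k+\sup_{j_k=0,\,j_{k-1},\dots,j_0}\ \sum_{n=0}^{k-1}\big(X_{n,j_{n+1}}-\delta|j_{n+1}-j_n|\big).\]
The supremum is nonnegative. By Lemma \ref{lpp}, with the rows in reverse order, its expectation is at most $C_\theta\delta k$.
\end{proof}

\subsection{Proof of the convergence to Brownian motion}

\begin{definition}
A \emph{stationary solution with slope $\theta$} is a random solution $h$ of linear growth on $[0,\infty)\times\R$, with $h(0,0)=0$, such that
\begin{enumerate}[i.]
\item the law of $\big(h(n+\cdot,y+\cdot)-h(n,y),\,\xi(n+\cdot,y+\cdot)\big)$ does not depend on $(n,y)\in\mathbb N_0\times\R$,
\item $h(n,\cdot)$ is independent of the restriction of $\xi$ to times larger than $n+\eps^2$,
\item $h(0,x)/x\to\theta$ almost surely as $|x|\to\infty$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{stationary}
Let $F''>0$ and $\theta\in\R$. Assume one of the following.
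\begin{enumerate}[(a)]
\item $h_\eps$ starts from $\theta x$, and $\tau_\eps$ is uniform on $\{1,\dots,N_\eps\}$ and independent of $\xi$, where $N_\eps\to\infty$.
\item $h_\eps$ is a stationary solution with slope $\theta$, and $\tau_\eps=1$.
\end{enumerate}
Then $h_\eps(\tau_\eps+\cdot,\cdot)-h_\eps(\tau_\eps,0)\to\cH B_\theta$ in law in $C([0,\infty)\times\R)$.
\end{theorem}

\begin{proof}
Adding a fixed integer to $\tau_\eps$ changes the law in question by $o(1)$ in total variation. We may therefore work with $\tau=\tau_\eps+1\geq2$. The noise shifted in time by $\tau$, $\tau-1$ or $\tau-2$ is again white, so the earlier results apply to it. Let
\[f_\eps=h_\eps(\tau,\cdot)-h_\eps(\tau,0),\qquad\Delta_n=h_\eps(n+1,0)-h_\eps(n,0).\]
The process $f_\eps$ has stationary increments. By Theorem \ref{harnack}, the negative parts of $\Delta_n$ have bounded moments, uniformly in $n\geq1$.

\emph{Step 1: the speed.} We claim that
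\begin{equation}\label{meanspeed}
\limsup_{\eps\to0}\E\Delta_\tau\leq v(\theta),\qquad\limsup_{\eps\to0}\E\Delta_{\tau-1}\leq v(\theta).
\end{equation}
Fix $\delta$, and take $S$ and $\hat h_\eps$ from Proposition \ref{speed}.

In case (a) we have $h_\eps\leq\hat h_\eps$. Rounding $n\geq1$ up to a multiple of $S$ and using the bound on the negative parts, we get
\[\E h_\eps(n,0)\leq n(v(\theta)+C_\theta\delta)+C_\theta S.\]
Moreover $\E\Delta_\tau=N_\eps^{-1}\E[h_\eps(N_\eps+2,0)-h_\eps(2,0)]$, and $\E|h_\eps(2,0)|$ is bounded by Proposition \ref{growth}. The same computation applies to $\Delta_{\tau-1}$. Let $\eps\to0$ and then $\delta\to0$.

In case (b), Lemma \ref{wp} gives $h_\eps\leq\hat h_\eps+D$ for an almost surely finite $D$. By the ergodic theorem, $h_\eps(n,0)/n$ converges to a limit with mean $\E\Delta_1\in(-\infty,\infty]$. Fatou's lemma and Proposition \ref{speed} give $\E\Delta_1\leq v(\theta)+C_\theta\delta$ for small $\eps$. This proves \eqref{meanspeed}.

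\emph{Step 2: the oscillation.} Let $W_\eps=(\Delta_{\tau-1}+\Delta_\tau)_+$. By Step 1 and the bound on the negative parts, $\E W_\eps\leq C$. We apply Theorem \ref{harnack} between the times $\tau-1$ and $\tau$, and between $\tau$ and $\tau+1$. For each $R\geq1$ this gives
\begin{equation}\label{osc}
\osc_{[-R,R]}f_\eps\leq W_\eps+K^R_\eps,
\end{equation}
where $K_\eps^R\geq0$ has bounded moments. In particular $\E\osc_{[0,1]}f_\eps\leq C$. The maximal ergodic inequality, applied to the sequence $(\osc_{[j,j+1]}f_\eps)_{j\in\Z}$, yields
\begin{equation}\label{lin}
\P\Big(\sup_x\frac{|f_\eps(x)|}{1+|x|}>A\Big)\leq\frac CA .
\end{equation}

\emph{Step 3: compactness.} By \eqref{lin} and Proposition \ref{growth}, the supremum of $|h_\eps(\tau+\cdot,\cdot)-h_\eps(\tau,0)|$ over $[0,1]\times[-3,3]$ is tight. Proposition \ref{modulus} and spatial stationarity show that $h_\eps(\tau+1,\cdot)-h_\eps(\tau+1,0)$ is tight in $C(\R)$ along any sequence $\eps\to0$. Hence so is $f_\eps$.

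Pass to a subsequence along which $f_\eps\to f$ in law, jointly with the shifted noise. For any $s>0$ and small $\eps$, the function $f_\eps$ is independent of the shifted noise after time $s$. So $f$ is independent of the noise at positive times. By \eqref{lin}, Theorem \ref{line} and the continuity of $\cH$,
\[h_\eps(\tau+\cdot,\cdot)-h_\eps(\tau,0)\to\cH f\quad\text{in law.}\]
By the remark on integer shifts, $\cH f(n,\cdot)-\cH f(n,0)$ has the law of $f$ for every $n$.

\emph{Step 4: identification.} The process $f$ has stationary increments and $\E\osc_{[0,1]}f<\infty$. By the ergodic theorem, $f(x)/x\to\Theta$ as $|x|\to\infty$, where $\Theta$ is integrable and $\E f(R)=R\,\E\Theta$ for integers $R$. Condition on $f$ and let $n\to\infty$ in Theorem \ref{kpzfacts}.ii. We find that $f$ has the law of $B_\Theta$, with $B$ independent of $\Theta$. It remains to show that $\Theta=\theta$.

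The variables $\Delta_\tau$ converge in law to $\cH f(1,0)$, and their negative parts are uniformly integrable. By Theorem \ref{kpzfacts}.i, Fatou's lemma and \eqref{meanspeed},
\[v(0)+\lambda\E\Theta^2=\E\,\cH f(1,0)\leq v(0)+\lambda\theta^2 .\]
Thus $\E\Theta^2\leq\theta^2$. On the other hand $\E f_\eps(R)=\theta R$, by spatial stationarity in case (a) and by the ergodic theorem in case (b). By \eqref{osc},
\[\E(|f_\eps(R)|-M)_+\leq\E W_\eps+\E(K_\eps^R-M)_+.\]
We truncate $f_\eps(R)$ at $\pm M$, let $\eps\to0$, and then let $M\to\infty$. This gives $|R\,\E\Theta-\theta R|\leq C$, with $C$ independent of $R$. Hence $\E\Theta=\theta$, so $\Theta$ has variance zero, and the proof is complete.
\end{proof}

\begin{remark}
We do not address the existence or uniqueness of stationary solutions at fixed $\eps$, and case (a) does not rely on them. Since $N_\eps$ is arbitrary, a diagonal argument shows that any limit points of the time averages, taken as $N\to\infty$ at fixed $\eps$, converge to the law of $\cH B_\theta$ as $\eps\to0$. We do not know whether the time average in (a), or the assumption $F''>0$, can be removed.
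\end{remark}

\begin{thebibliography}{DDGLR23}

\bibitem[AC24]{AC24} A.~Adhikari and S.~Chatterjee. An invariance principle for the 1D KPZ equation. \emph{Ann. Probab.} 52, 2024.

\bibitem[AJRS22]{AJRS22} T.~Alberts, C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

\bibitem[Ang88]{Ang88} S.~Angenent. The zero set of a solution of a parabolic equation. \emph{J. Reine Angew. Math.} 390, 1988.

\bibitem[BD98]{BD98} M.~Bou\'e and P.~Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26, 1998.

\bibitem[BG97]{BG97} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183, 1997.

\bibitem[BL19]{BL19} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.} 72, 2019.

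\bibitem[Bor84]{Bor84} C.~Borell. On polynomial chaos and integrability. \emph{Probab. Math. Statist.} 3, 1984.

\bibitem[BQS11]{BQS11} M.~Bal\'azs, J.~Quastel and T.~Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem[BS91]{BS91} G.~Barles and P.~E.~Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4, 1991.

\bibitem[CP15]{CP15} E.~Cator and L.~P.~R.~Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125, 2015.

\bibitem[DDGLR23]{DDGLR23} T.~D.~Drivas, A.~Dunlap, C.~Graham, J.~La and L.~Ryzhik. Invariant measures for stochastic conservation laws on the line. \emph{Nonlinearity} 36, 2023.

\bibitem[DGP17]{DGP17} J.~Diehl, M.~Gubinelli and N.~Perkowski. The Kardar-Parisi-Zhang equation as scaling limit of weakly asymmetric interacting Brownian motions. \emph{Comm. Math. Phys.} 354, 2017.

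\bibitem[DGR21]{DGR21} A.~Dunlap, C.~Graham and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382, 2021.

\bibitem[ES26]{ES26} S.~Esquivel and F.~Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

\bibitem[GK26]{GK26} Y.~Gu and T.~Komorowski. The Gaussian structure of a perturbed KPZ. arXiv:2606.07353.

\bibitem[GP16]{GP16} M.~Gubinelli and N.~Perkowski. The Hairer-Quastel universality result at stationarity. \emph{RIMS K\^oky\^uroku Bessatsu} B59, 2016.

\bibitem[GP17]{GP17} M.~Gubinelli and N.~Perkowski. KPZ reloaded. \emph{Comm. Math. Phys.} 349, 2017.

\bibitem[HL18]{HL18} M.~Hairer and C.~Labb\'e. Multiplicative stochastic heat equations on the whole space. \emph{J. Eur. Math. Soc.} 20, 2018.

\bibitem[HQ18]{HQ18} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6, e3, 2018. Numbering as in arXiv:1512.07845.

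\bibitem[HS17]{HS17} M.~Hairer and H.~Shen. A central limit theorem for the KPZ equation. \emph{Ann. Probab.} 45, 2017.

\bibitem[HX19]{HX19} M.~Hairer and W.~Xu. Large scale limit of interface fluctuation models. \emph{Ann. Probab.} 47, 2019.

\bibitem[JRS22]{JRS22} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Ergodicity and synchronization of the Kardar-Parisi-Zhang equation. arXiv:2211.06779.

\bibitem[KPZ86]{KPZ86} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.

\bibitem[KWX24]{KWX24} F.~Kong, H.~Wang and W.~Xu. Hairer-Quastel universality for KPZ -- polynomial smoothing mechanisms, general nonlinearities and Poisson noise. arXiv:2403.06191.

\bibitem[Mar02]{Mar02} J.~B.~Martin. Linear growth for greedy lattice animals. \emph{Stochastic Process. Appl.} 98, 2002.

\bibitem[PR19]{PR19} N.~Perkowski and T.~C.~Rosati. The KPZ equation on the real line. \emph{Electron. J. Probab.} 24, 2019.

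\bibitem[PV25]{PV25} N.~Perkowski and C.~Villanueva Mariz. Coming up from $-\infty$ for KPZ via stochastic control. arXiv:2508.18140.

\bibitem[SS26]{SS26} J.~Sauer and R.~Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

\bibitem[Wal86]{Wal86} J.~B.~Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer, 1986.

\bibitem[Yan25]{Yan25} K.~Yang. KPZ equation from a class of nonlinear SPDEs in infinite volume. arXiv:2507.10545.

\bibitem[ZZZ22]{ZZZ22} X.~Zhang, R.~Zhu and X.~Zhu. Singular HJB equations with applications to KPZ on the real line. \emph{Probab. Theory Related Fields} 183, 2022.

\end{thebibliography}

\end{document}
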